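\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\m}{\mc M}
\newcommand{\mb}{\overline{\mc M}}
\newcommand{\Yb}{\overline Y}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\DM}{\on{DM}}
\newcommand{\CH}{\on{CH}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Hur}{\on{Hur}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\GL}{\on{GL}}
\newcommand{\PGL}{\on{PGL}}

\title{Mixed Tate motives and moduli spaces of curves of arbitrary genus}
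\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
This paper determines all $g$, $n$ and all subrings $\La\subset\Q$ for which the motive of the moduli stack $\m_{g,n}$ over $\Spec(\Z)$, with coefficients in $\La$, is mixed Tate. Apart from the case $g=0$, due to Soud\`eres, this happens exactly when $3g+2n\le 24$ and $(2g+1)!$ is invertible in $\La$. The Beilinson--Soul\'e vanishing conjecture with $\Z$ coefficients is proved for all these $(g,n)$.

The positive part rests on a study of Chow groups with controlled denominators. The obstruction at a prime $p\le 2g+1$ is a Chern class which vanishes in characteristic $p$, and which Breuil--Kisin cohomology prevents from coming from the boundary in the way a Tate motive would require.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In \cite{Sou}, I. Soud\`eres studies the moduli spaces $\m_{0,n}$ in M. Spitzweck's category of motives over $\Spec(\Z)$ with $\Z$ coefficients. His Theorem 3.8 says that the motive of $\m_{0,n}$ is mixed Tate and has the Beilinson--Soul\'e vanishing property. These are the two hypotheses of M. Levine's theory of motivic fundamental groups \cite{Lev}, and the motivic Grothendieck--Teichm\"uller group of \cite{Sou} is built on them.

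In positive genus, the known results concern the fibres over fields. S. Canning, H. Larson, S. Payne and T. Willwacher show that the rational cohomology of $\m_{g,n}(\C)$ is of Tate type if and only if $g=0$ or $3g+2n\le24$ \cite[Theorem 1.5]{CLPW}. The last two authors recently obtained the same range for polynomial point counts \cite{PW}. For Chow groups with $\Q$ coefficients, the Chow--K\"unneth generation property is established for many $\m_{g,n}$ in \cite{CL,CLP}, after P. Belorousski's work in genus one \cite{Bel}. Integral results in genus one are found in \cite{Bis,BDL}.

We settle the question for the motive itself, over $\Spec(\Z)$, in every genus and for every ring of coefficients $\La\subset\Q$. Theorem \ref{main} states that, for $g\ge1$,
\[
M(\m_{g,n})\ \text{is mixed Tate}\quad\Longleftrightarrow\quad
3g+2n\le24\ \text{ and }\ (2g+1)!\in\La^\times .
\]
It also gives the Beilinson--Soul\'e vanishing, with $\Z$ coefficients, for the $47$ pairs with $g\ge1$ and $3g+2n\le 24$. In particular the motive with $\Z$ coefficients is mixed Tate in genus zero only. The necessity of the inequality $3g+2n\le24$ is taken from \cite{CLPW}; the rest is proved below.

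The condition on $\La$ is not explained by the automorphisms of smooth curves. For instance $\m_{1,5}$ and $\m_{2,7}$ are schemes with rationally Tate motives, and yet $2,3$, respectively $2,3,5$, have to be inverted. Likewise $7$ has to be inverted for $\m_4$, although no smooth complex curve of genus $4$ has an automorphism of order $7$.

Several ideas come from earlier work. The use of symmetries of stable graphs to reach the bound $24$ appears, for cohomology, in \cite{CLPW}. Parametrizing pointed curves by independent conditions on linear systems is the method of \cite{CL}. The Chern classes of Section \ref{small} were studied by G. van der Geer and T. Ekedahl \cite{vdG,EvdG}. Our Frobenius argument is modelled on M. Raynaud's theorem on group schemes \cite{Ray}; see \cite{FKW,LL,Bha} for related uses of prismatic cohomology.

The text is divided in the following way.
\begin{itemize}
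\item Section \ref{review} recalls what we need about Spitzweck's category and about motives of stacks, and approximates these stacks by smooth projective schemes.
\item Section \ref{geometry} describes the boundary strata of $\mb_{g,n}$. It then shows that, for $3g+2n\le24$, suitable covers of them acquire no new cycles over field extensions once $(2g+1)!$ is inverted.
\item Section \ref{motive} states the main theorem and proves its positive part.
\item Section \ref{small} proves that each prime $p\le2g+1$ is an obstruction, for all $g\ge1$ and all $n$.
\item The last section lists what is left open.
\end{itemize}

\section{Short review of motives over $\Spec(\Z)$}\label{review}
Throughout, $\La$ is a subring of $\Q$ and $2g-2+n>0$.

\subsection{Spitzweck's category}
For a scheme $B$, let $\DM(B,\La)$ be the stable $\infty$-category of modules over Spitzweck's spectrum with $\La$ coefficients \cite{Spi}. It has the six operations, and restriction to the points of $B$ is conservative \cite{CD}. It is oriented, so it has Chern classes, Gysin triangles and Gysin morphisms, compatible with transversal base change \cite{Deg}. See also \cite[\S2]{Sou}.

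Let $Y$ be smooth over a field or a Dedekind ring of mixed characteristic. Then $H^k(Y,\La(j))=\on{Hom}(M(Y),\La(j)[k])$ is motivic cohomology. It vanishes for $j<0$ and for $k>2j$. Over a field, the group with supports $H^{2j}_D(Y,\La(j))$ is the Chow group of cycles of codimension $j$ lying on $D$. For a closed point $i$ of a Dedekind base one has $i^!\La\simeq\La(-1)[-2]$ \cite[\S7]{Spi}.

For $j\ge1$ the groups $H^k(\Spec\Z,\Z(j))$ are finitely generated, and zero unless $1\le k\le 2j-1$. Moreover $H^*(\F_p,\Z_{(p)}(j))=0$. These are consequences of the theorems of Borel, Quillen and Voevodsky; see \cite{Kah} and \cite[Theorem 2.10]{Sou}.

\begin{defn}
A motive is \emph{mixed Tate} if it lies in the localizing subcategory generated by the $\La(j)$, $j\in\Z$. It is \emph{pure Tate} if it is a finite sum of objects $\La(j)[2j]$. We say that $Y$ satisfies (BS) with $\La$ coefficients if $H^k(Y,\La(j))=0$ for $k<0$, and for $k=0$ and $j>0$.
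\end{defn}

\begin{lem}\label{spec}
\begin{enumerate}
\item[(i)] If $Y$ is smooth over $\Z$ or over a discrete valuation ring of mixed characteristic, every class in $H^{2j}(-,\La(j))$ of the generic fibre extends to $Y$.
\item[(ii)] Over such a valuation ring, a morphism of motives $M\to\La(j)[2j]$ which vanishes at the generic point vanishes at the closed point.
\item[(iii)] If $Y$ is smooth over $\Z$ and satisfies (BS) with $\Q$ coefficients, it does so with $\Z$ coefficients.
\end{enumerate}
\end{lem}
\begin{proof}
Use the localization triangle. The obstruction in (i) lies in the groups $H^{2j-1}(-,\La(j-1))=0$ of the closed fibres. In (ii) the morphism factors through $i_*\La(j-1)[2j-2]\to\La(j)[2j]$, whose restriction to the closed point lies in $H^2(\text{residue field},\La(1))=0$.

For (iii), the motivic cohomology of a field with finite coefficients vanishes in negative degrees \cite{Voe,GL}. By coniveau and localization the same holds for $Y$. Hence $H^k(Y,\Z(j))$ is torsion free for $k\le0$.
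\end{proof}

\subsection{Motives of stacks}
Put $X=\mb_{g,n}$, over $\Z$. It is smooth and proper, its coarse space is projective, and its boundary is a relative normal crossing divisor. Let $\mc V$ be the direct image of $\omega(\sum x_i)^{\otimes3}$ from the universal curve. This sheaf is very ample, so no nontrivial automorphism of a stable curve acts on the fibre of $\mc V$ by a scalar.

Let $Y$ be a smooth stack, representable and quasi-projective over $X$. The surjections $\mc O^r\to\mc V$ on $Y$ form a smooth quasi-projective scheme $Y_r$. Following Totaro and Morel--Voevodsky one sets
\[
M(Y)=\on{colim}_r M(Y_r).
\]
For a scheme this is the usual motive. By homotopy invariance and purity, $Y$ and $Y_r$ have the same cohomology in a given weight when $r$ is large. So Lemma \ref{spec} applies to $Y$, and over a field $H^{2j}(Y,\La(j))$ is the Chow group of \cite{EG}. Gysin triangles pass to the colimit.

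\begin{lem}\label{summand}
Let $f:Y'\to Y$ be a projective representable morphism of such stacks, of the same dimension and of degree $\delta\in\La^\times$. Then $M(Y)$ is a direct summand of $M(Y')$.
\end{lem}
\begin{proof}
The Gysin morphisms $M(Y_r)\to M(Y'_r)$ induce a map $M(Y)\to M(Y')$. By the projection formula, its composite with $f_*$ is $\delta$ on each $M(Y_r)$. The composite is therefore bijective on maps from compact objects, so it is an isomorphism.
\end{proof}

\subsection{Approximation by projective schemes}
For a prime $p$, put $k=\overline\F_p$, $W=W(k)$ and $K=W[1/p]$, and fix an embedding $K\subset\C$. The next lemma is the Godeaux--Serre construction in the form given by A. Kresch and A. Vistoli \cite{KV}.

\begin{lem}\label{approx}
\begin{enumerate}
\item[(i)] Let $Y\to X$ be finite and representable, with $Y$ smooth over $\Z$ with geometrically connected fibres of dimension $d$. Assume that $2$ and the orders of all stabilizers of $Y$ are invertible in $\La$. For every prime $p$ there are a smooth projective $\Z_{(p)}$-scheme $Z$ of relative dimension $d$ and a morphism $Z\to Y_{\Z_{(p)}}$ of degree invertible in $\La$.
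\item[(ii)] Let $w,q\ge1$. There are a smooth projective $W$-scheme $Z$ of relative dimension at least $w+2$ and a morphism $Z\to X$ with the following properties. The preimage of the boundary is a relative strict normal crossing divisor, and $H^{2w}(X(\C),\Z/q)\to H^{2w}(Z(\C),\Z/q)$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
Work over $\Z_{(p)}$ in (i), and over $W$ with $Y=X$ in (ii). Let $P\to Y$ be the bundle of lines in $\mc V^{\oplus r}$, and $P^\circ\subset P$ the open set with trivial stabilizers. The complement of $P^\circ$ has codimension at least $r$ in each fibre.

Let $a$ be the least common multiple of the orders of the stabilizers. By taking norms, $\mc O_P(a)$ descends to the coarse space $P_c$. Twisted by a sufficiently ample bundle from the coarse space of $Y$, it becomes an ample bundle $L$ on $P_c$; compare \cite[Lemma 2]{KV}. Embed $P_c$ by $L^{2^b}$ with $b$ large.

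Cut the special fibre of $P_c$ by successive hypersurfaces until its dimension is $r-1$. By Bertini's theorem we may keep the part in $P^\circ$ smooth and lower the dimension of the remainder at each step, so that the remainder ends up empty. Over $\F_p$ this is possible in all large degrees \cite{Poo}, and we take the degrees to be powers of $2$. Lifting the equations gives a smooth projective scheme $Z\subset P^\circ$.

For (i) take $r=d+1$. The degree of $Z\to Y$ is a power of $a$ times a power of $2$.

For (ii) take $r$ large and use hyperplanes transversal to the boundary strata. Their lifts are Zariski dense in the Grassmannian, so we may take them general over $\C$. The maps
\[
H^{2w}(X(\C))\to H^{2w}(P(\C))\to H^{2w}(P^\circ(\C))\to H^{2w}(Z(\C))
\]
are then injective, the last one by the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{GM}. Finally, blowing up the boundary strata in order of increasing dimension makes the normal crossings strict. The centres are smooth over $W$, and blowing up is injective on cohomology.
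\end{proof}

\section{Geometry of the moduli spaces $\mb_{g,n}$}\label{geometry}
\subsection{On the boundary}
Assume $g\ge1$, and let $\Gamma$ be a stable graph of type $(g,n)$. Write $\m_\Gamma\subset\mb_\Gamma$ for the products of the moduli spaces attached to its vertices. Let $A_\Gamma\subset\Aut\Gamma$ be the $2$-group generated by the reversals of the loops, and put
\[
Y_\Gamma=[\m_\Gamma/A_\Gamma]\ \subset\ \Yb_\Gamma=[\mb_\Gamma/A_\Gamma].
\]
The stack $\Yb_\Gamma$ is smooth over $\Z$, and finite and representable over $X$ \cite[XII.10]{ACG}. Put $N_{h,l,m}=[\m_{h,2l+m}/(\Z/2)^l]$. This stack classifies smooth curves of genus $h$ with $l$ unordered pairs of points and $m$ further points, all distinct. Then $Y_\Gamma$ is the product of the $N_{h,l,m}$ attached to the vertices, where $h$ is the genus, $l$ the number of loops and $m$ the number of other half-edges.

\begin{lem}\label{graphs}
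\begin{enumerate}
\item[(i)] Every vertex satisfies $3(h+l)+2m\le3g+2n$.
\item[(ii)] The order of $\Aut\Gamma$, and that of any stabilizer of $X$ in any characteristic, has no prime factor larger than $2g+1$.
\item[(iii)] Every boundary stratum of $\Yb_\Gamma$ has a finite \'etale cover by some $Y_{\Gamma'}$, of degree dividing $|\Aut\Gamma'|$, where $\Gamma'$ is a stable graph of type $(g,n)$ with more edges than $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Remove the vertex. Suppose that the remaining components have genus $g_c$ and $n_c$ legs, and were attached by $k_c\ge1$ edges. The difference of the two sides is $\sum_c(3g_c+k_c+2n_c-3)$. Each term is nonnegative because $2g_c-2+k_c+n_c>0$.

(ii) Attach $h$ loops to each vertex of genus $h$. Then $\Aut\Gamma$ acts faithfully on the homology $\Z^g$ of the resulting graph, so its prime factors are at most $g+1$.

The forgetful maps to $\mb_g$, or to $\mb_{1,1}$, are representable. The stabilizers of $\mb_{1,1}$ have order dividing $24$. For $g\ge2$, the automorphisms of a stable curve act faithfully on its generalized Jacobian \cite[Theorem 1.13]{DM}. They thus act faithfully on a Tate module of rank at most $2g$, with characteristic polynomials in $\Z[t]$. An element of prime order $p$ forces $p-1\le2g$.

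(iii) The stratum given by a contraction $c:\Gamma'\to\Gamma$ is $[\m_{\Gamma'}/H]$, where $H$ consists of the $\sigma\in\Aut\Gamma'$ with $c\sigma\in A_\Gamma c$. A loop of $\Gamma'$ is either contracted or sent to a loop. Hence $A_{\Gamma'}\subset H$.
\end{proof}

\subsection{Cycles and field extensions}
In the rest of this section all stacks are quotient stacks of finite type over $\Q$, and $2\in\La^\times$.

\begin{defn}
A stack $Y$ is \emph{CK} if $\CH_*(Y)\otimes\La\to\CH_*(Y_F)\otimes\La$ is onto for every field $F\supset\Q$. An \emph{envelope} is a proper representable morphism whose fibre over any field-valued point has a zero-cycle of degree invertible in $\La$. A linear group is \emph{admissible} if it is connected and split and the order of its Weyl group is invertible in $\La$.
\end{defn}
The first notion is the weak Chow K\"unneth property of B. Totaro \cite{Tot}. Note that a proper representable map with at most two points in each geometric fibre is an envelope onto its image.

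\begin{lem}\label{perm}
\begin{enumerate}
\item[(i)] The property CK passes to open substacks, products, vector bundles and projective bundles. A stack stratified by CK stacks is CK.
\item[(ii)] If $Y'\to Y$ is an envelope, or a torsor under an admissible group, and $Y'$ is CK, then $Y$ is CK.
\end{enumerate}
\end{lem}
\begin{proof}
If $Y$ is CK, the exterior product $\CH(Y)\otimes\CH(T)\otimes\La\to\CH(Y\times T)\otimes\La$ is onto for every $T$. This follows by noetherian induction on $T$, on passing to generic fibres, and it treats products. The rest of (i) follows from localization and the bundle formulas.

Push-forward along an envelope is onto over every field. For a torsor under $G$, choose a split maximal torus and a Borel subgroup $T\subset B\subset G$. The group $\CH(Y'_F)$ is the quotient of $\CH((Y'/T)_F)$ by the images of the first Chern classes of the characters of $T$. Descending induction on the dimension of cycles shows that $Y'/T$ is CK. So is $Y'/B$, by homotopy invariance. Finally $Y'/B\to Y$ is an envelope, since the top Chern class of a fibre has degree equal to the order of the Weyl group.
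\end{proof}

\begin{lem}\label{linear}
Let $N$ be a vector bundle on a smooth projective CK variety $S$. Let $V^\circ\subset H^0(S,N)$ be an open set of sections whose zero schemes are smooth curves $C$ with $H^0(S,N)\to H^0(C,N|_C)$ onto. Consider the pairs $(s,\Sigma)$, where $s\in V^\circ$ and $\Sigma\subset C$ consists of $l$ unordered pairs and $m$ points, all distinct, with $H^1(C,N|_C(-\Sigma))=0$. These pairs form a CK scheme.
\end{lem}
\begin{proof}
The configurations $\Sigma\subset S$ form a CK scheme, the quotient of an open subset of $S^{2l+m}$ by $(\Z/2)^l$. Over the open set where $H^0(S,N)\to H^0(\Sigma,N)$ is onto, the kernels form a vector bundle. Our scheme is open in it.
\end{proof}
If $S$ is a rational surface and $N=\mc O(C)$, the surjectivity hypothesis holds because $H^1(S,\mc O)=0$. The vanishing of $H^1$ is then automatic when $C^2-\deg\Sigma>2h-2$, where $h$ is the genus of $C$.

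\subsection{Covers of the line}
Let $\Hur_{d,h,n}$ be the stack of covers $\pi:C\to\p^1$ of degree $d$, with $C$ smooth and connected of genus $h\ge2$, together with $n$ distinct points of $C$. Let $G^1_d\to\m_h$ be the proper stack of pencils of degree $d$. Then $\Hur_{d,h,n}$ is a $\PGL_2$-torsor over the base point free locus in $G^1_d\times_{\m_h}\m_{h,n}$.

For $d=3,4,5$ we use the structure theorems of \cite{Mir,CE,Cas}, which are equivalences of stacks by \cite[\S3]{LVW}. The curve $C$ lies in $\p(\mc E)$, where $\mc E=(\pi_*\mc O_C/\mc O)^\vee$ has rank $d-1$ and degree $h+d-1$. The cover is equivalent to the following data.
\begin{itemize}
\item For $d=3$: a section of $\Sym^3\mc E\otimes\det\mc E^\vee$, which is the equation of $C$.
\item For $d=4$: a bundle $\mc F$ of rank $2$, an isomorphism $\det\mc F\simeq\det\mc E$, and a section of $\mc F^\vee\otimes\Sym^2\mc E$ whose zero scheme is $C$.
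\item For $d=5$: a bundle $\mc F$ of rank $5$, an isomorphism $\det\mc F\simeq(\det\mc E)^2$, and a section of $\wedge^2\mc F\otimes\mc E\otimes\det\mc E^\vee$ whose Pfaffians define $C$.
\end{itemize}
Thus $\Hur_{d,h,0}$ is stratified, according to the splitting types of $\mc E$ and $\mc F$, by quotients $[V^\circ/G]$ with $V^\circ$ open in the space $V$ of sections. Here $G=\Aut\mc E$ for $d=3$. For $d=4,5$ it is the subgroup $\det b=(\det a)^{d-3}$ of $\Aut\mc E\times\Aut\mc F$. The group $G$ is connected and split, and it is admissible when $d!\in\La^\times$.

\begin{lem}\label{hurwitz}
Assume $d!\in\La^\times$. The following stacks are CK:
\begin{enumerate}
\item[(a)] $\Hur_{2,h,n}$ for $n\le2h+5$, and $\Hur_{3,h,n}$ for $n\le h+7$;
\item[(b)] for $h=5,6$ and $n\le16-2h$, the open part of $\Hur_{4,h,n}$ where $C$ is not hyperelliptic, trigonal or a plane quintic;
\item[(c)] $\Hur_{4,h,n}$ and $\Hur_{5,h,n}$ for $n\le2$.
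\end{enumerate}
\end{lem}
\begin{proof}
(a) Double covers are the smooth curves $y^2+ay+b=0$ on a Hirzebruch surface, with $a,b$ forms of degrees $h+1$ and $2h+2$, modulo the split solvable group of substitutions $y\mapsto cy+a'$. They have $C^2=4h+4$. Triple covers have $C^2=3h+6$ in $\p(\mc E)$. Apply Lemmas \ref{linear} and \ref{perm}.

(b) Write $\mc F=\mc O(f_1)\oplus\mc O(f_2)$ with $f_1\le f_2$ and $f_1+f_2=h+3$. The sections of $\mc E(-2)$ give the canonical map of $C$, and they embed the fibres of $\p(\mc E)$ as planes; see \cite[\S6]{Sch}. The quadrics through the canonical curve pull back to sections of $\mc F(-4)$. If $f_1\le3$, they all contain the conic of each plane defined by $\mc O(f_2)$. This contradicts Petri's theorem that $C$ is cut out by quadrics. So $(f_1,f_2)$ is $(4,4)$ or $(4,5)$.

Take $S=\p(\mc E)$ and $N=\mc F^\vee\otimes\mc O_S(2)$. Then $H^1(S,N\otimes N^\vee)=H^1(\p^1,\mc End\,\mc F)=0$ and $H^2(S,N^\vee)=0$. The Koszul resolution of $C$ shows that $H^0(S,N)\to H^0(C,N|_C)$ is onto. The summands of $N|_C$ have degrees $4h+12-4f_i\ge16$, and $16-n>2h-2$. Lemma \ref{linear} applies.

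(c) Fix $\mc E$ and $\mc F$. For $d=4$ put $S=\p(\mc E)$. For $d=5$ put $S=\p(\mc E)\times_{\p^1}\Gr(2,\mc F)$. In the latter case the bivector $s(x)$ has rank exactly $2$ at each $x\in C$, since otherwise the Pfaffians would all lie in $\mathfrak m_x^2$. So it determines a plane $\Pi$ with $s(x)\in\wedge^2\Pi$. In both cases the universal curve over $V^\circ$ is cut out of $V^\circ\times S$ by equations linear in $s$.

Let $I\subset V\times S\times S$ be defined by these equations at two points of $S$. It is enough to prove that $I$ is CK. Indeed this treats the fibre square of the universal curve, hence also the universal curve, because the projection has a section and so is an envelope. The case $n=0$ is clear.

The group $\GL_2$ acts on $I$, and it has two orbits on $\p^1\times\p^1$, with admissible stabilizers. By Lemma \ref{perm}(ii) it suffices to treat the fibres of $I$ over $(t_1,t_2)=(0,0)$ and $(0,\infty)$. Over each orbit of $\Aut\mc E\times\Aut\mc F$ in $S_{t_1}\times S_{t_2}$, the scheme $I$ is a vector bundle. We are reduced to the following claim, for a bundle $\mc G$ on $\p^1$ of rank at most $d$: the group $\Aut\mc G$ has finitely many orbits on $\Gr(a,\mc G_{t_1})\times\Gr(a,\mc G_{t_2})$, and they are defined over $\Q$ and CK.

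If $t_1=t_2$, the group acts through the parabolic subgroup fixing the Harder--Narasimhan flag. A flag with two subspaces is a representation of a Dynkin quiver of type $A$ or $D$. By Gabriel's theorem there are finitely many orbits, each with a rational point whose stabilizer is an extension of a product of general linear groups by a unipotent group.

If $t_1\ne t_2$, the group acts through $(U\times U)\rtimes L$, where $U\rtimes L$ is the same parabolic. The factor $U\times U$ moves both subspaces to graded ones, and $L$ then moves them to coordinate subspaces. The stabilizer of such a pair is the unit group of an algebra and contains the diagonal torus, so it is connected and split.

In both cases each orbit is the quotient of an open subset of an affine space by an admissible group. This proves the claim.
\end{proof}

\subsection{The stacks $N_{h,l,m}$}
\begin{prop}\label{vertex}
If $3(h+l)+2m\le24$, and $2$ and $(2h+1)!$ are invertible in $\La$, then $N_{h,l,m}$ is CK.
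\end{prop}
\begin{proof}
The map $\m_{h,2l+m}\to N_{h,l,m}$ is an envelope. For $h=0$ its source is open in an affine space, and we are done.

\emph{Genus one.} Let $\mc C\to\m_{1,1}$ be the universal curve. Let $T_j$ be the stack of curves of genus one with a class $L\in\Pic^3$ and points $x_1,\dots,x_j$, not necessarily distinct. Taking $x_1$ as origin identifies $T_j$ with the fibre power $\mc C^j$. We show by induction that $T_j$ is CK for $1\le j\le9$.

The loci $x_a=x_b$ are copies of $T_{j-1}$. For $j=9$ the locus $3L\sim\sum x_a$ is a copy of $T_8$, as $x_9$ is determined there. Outside these loci $H^1(3L-\sum x_a)=0$. The remaining open set is the quotient by $\mathbb G_m$ and $\PGL_3$ of a scheme as in Lemma \ref{linear}, formed of plane cubics with $j$ points. This completes the induction, and $\m_{1,1}$ is CK as well, by the zero section.

Now $3l+2m\le21$. If $m=0$, ordering one pair reduces us to $N_{1,l-1,2}$, with $l\le7$. So we may assume $m\ge1$ and $l+m\le10$. Since $\Sym^2\mc C$ is a projective bundle over $\mc C$, the stack $N_{1,l,m}$ is open in an iterated projective bundle over $\mc C^{l+m-1}$. Hence it is CK.

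\emph{Genus two.} Let $\mc C\to\m_2$ be the universal curve and $\omega$ its canonical class. Taking products over $\m_2$, put
\[
P_{l,m}=(\Sym^2\mc C)^l\times\mc C^m,\qquad Q_{l,m}=\Pic^3\times P_{l,m}.
\]
The stack $N_{2,l,m}$ is open in $P_{l,m}$. We show, by induction on the dimension, that $Q_{l,m}$ is CK for $3l+2m\le15$ and that $P_{l,m}$ is CK for $3l+2m\le18$. In each dimension we treat the $Q$'s first.

Write $(L,D_1,\dots,D_l,x_1,\dots,x_m)$ for a point of $Q_{l,m}$, and $\Sigma=\sum D_i+\sum x_j$. The following closed loci are CK by induction.
\begin{itemize}
\item The locus where $L\sim\omega+x$ for some $x$ is $P_{l,m+1}$.
\item The locus $D_i\sim\omega$ is a projective bundle over $Q_{l-1,m}$.
\item The locus where $\Sigma$ is not reduced is a union of images of $Q_{l,m-1}$, $Q_{l-1,m+1}$ and $Q_{l-2,m+3}$ under finite maps with at most two points in each fibre.
\end{itemize}
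Outside them, the pencils $\omega$ and $L$ embed the curve in $\p^1\times\p^1$ with bidegree $(3,2)$ and normal bundle $3\omega+2L$. The group $H^1(3\omega+2L-\Sigma)$ is dual to $H^0(\Sigma-2\omega-2L)$, and the latter divisor has degree $2l+m-10$. So it vanishes, except when $(l,m)=(5,0)$ and $\Sigma\sim2\omega+2L$. On this exceptional locus $D_5$ is determined by the other data, because $D_5\not\sim\omega$; the locus is therefore open in $Q_{4,0}$. What remains is CK by Lemma \ref{linear}, after dividing by $\mathbb G_m$ and $\PGL_2\times\PGL_2$.

For $m\le9$, the stack $P_{0,m}$ is stratified by copies of $\m_{2,j}$ with $j\le9$, which are CK by Lemma \ref{hurwitz}(a). For $l\ge1$, the locus $D_l\sim\omega$ in $P_{l,m}$ is a projective bundle over $P_{l-1,m}$, and its complement is open in $\Pic^2\times P_{l-1,m}$. The map $L\mapsto2L-2\omega$, of degree $16$, makes $Q_{l-1,m}$ an envelope of this last stack. The induction is complete.

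\emph{Genus $3\le h\le8$.} Here $n=2l+m\le16-2h$, and we show that $\m_{h,n}$ is CK. A hyperelliptic curve has one $g^1_2$, and a trigonal curve of genus $h\ge4$ has at most two $g^1_3$'s. So the hyperelliptic locus, and for $h\ge4$ the trigonal locus, are CK by Lemma \ref{hurwitz}(a). Smooth plane quartics and quintics have a unique plane embedding, with $C^2=16$ and $C^2=25$. Their loci are CK by Lemma \ref{linear}. This settles $h=3,4$. For $h\ge5$ let $U\subset\m_{h,n}$ be the open complement of all these loci.

Put $d=4$ for $h=5,6$ and $d=5$ for $h=7,8$. We claim that $G^1_d\to\m_h$ is an envelope. For a Brill--Noether general curve, $G^1_d=W^1_d$ has dimension $\rho=2d-h-2\in\{0,1\}$, and
\[
\theta^\rho\cdot[W^1_d]=\frac{h!}{(h-d+1)!\,(h-d+2)!}=10,\ 5,\ 35,\ 14\qquad(h=5,6,7,8)
\]
by \cite[Chapter V]{ACGH}. The class $2(2h-2)^2\theta$ comes from a line bundle over the field of definition: pull back $2\theta$ from $\Pic^0$ by $L\mapsto(2h-2)L-d\omega$. So $G^1_d$ of a general curve has a zero-cycle of degree invertible in $\La$. Any $F$-point of $\m_h$ lifts to an $F$-point of the smooth scheme of frames of $\mc V$. Specializing the zero-cycle from the generic point along a regular system of parameters proves the claim.

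Write $G_d$ for $G^1_d\times_{\m_h}U$. Every pencil in $G_4$ is base point free, so $G_4$ is CK by Lemma \ref{hurwitz}(b) or (c). For $h=5,6$ it is an envelope of $U$, and we are done.

For $h=7,8$, every class on $U_F$ is pushed forward from $(G_5)_F$. The base point free part of $G_5$ is CK by Lemma \ref{hurwitz}(c). So, modulo classes defined over $\Q$, our class comes from the pencils with a base point. These are parametrized bijectively by the universal curve over $G_4$. The class therefore comes from $(G_4)_F$, and it is defined over $\Q$.
\end{proof}

\section{The motive of $\m_{g,n}$}\label{motive}
\begin{thm}\label{main}
Let $2g-2+n>0$ and let $\La$ be a subring of $\Q$. Consider motives in $\DM(\Spec\Z,\La)$.
\begin{enumerate}
\item[(i)] $M(\m_{g,n})$ is mixed Tate if and only if either $g=0$, or $3g+2n\le24$ and $(2g+1)!\in\La^\times$. It is then compact.
\item[(ii)] If $g=0$ or $3g+2n\le24$, then $\m_{g,n}$ and $\mb_{g,n}$ satisfy (BS) over $\Spec(\Z)$ with $\Z$ coefficients.
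\item[(iii)] Let $g\ge1$ and $3g+2n\le24$. Then $M(\mb_{g,n})$ is pure Tate if $(2g+1)!\in\La^\times$, and it is not mixed Tate otherwise.
\end{enumerate}
\end{thm}
The case $g=0$ is \cite[Theorems 3.5 and 3.8]{Sou}. This section proves the other positive assertions; the negative ones are proved in Section \ref{small}. We first pass from cycles over $\Q$ to motives over $\Z$.

\begin{prop}\label{pure}
Let $Y$ and $\La$ be as in Lemma \ref{approx}(i). If $Y_\Q$ is CK, then $M(Y)$ is pure Tate over $\Spec(\Z)$.
\end{prop}
\begin{proof}
By Lemmas \ref{approx}(i) and \ref{summand}, over each $\Z_{(p)}$ the motive $M=M(Y)$ is a summand of the motive of a smooth projective scheme $Z$. In particular $M_\Q$ is a Chow motive.

Totaro's theorem \cite[Theorem 4.1]{Tot} says that a Chow motive with coefficients in a principal ideal domain is pure Tate as soon as its Chow groups surject onto those over every field extension. Applied to the dual of $M_\Q$, it gives an isomorphism $M_\Q\to T_\Q$ with $T$ pure Tate. By Lemma \ref{spec}(i) this extends to a morphism $f:M\to T$ over $\Z$.

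Fix $p$ and work over $\Z_{(p)}$. By duality, morphisms between $M$ and $T$ and their endomorphisms are given by classes in the groups $H^{2j}(-,\La(j))$ of $Z$, of $Z\times Z$ and of the base. By Lemma \ref{spec}(i) the inverse of $f_\Q$ extends to $f':T\to M$. The maps $ff'-1$ and $f'f-1$ vanish over $\Q$, hence over $\F_p$ by Lemma \ref{spec}(ii). So $f$ is an isomorphism at every point of $\Spec(\Z)$.
\end{proof}

\begin{proof}[Proof of the positive part of Theorem \ref{main}]
Let $g\ge1$, $3g+2n\le24$ and $(2g+1)!\in\La^\times$. By Lemma \ref{graphs}(i) and Proposition \ref{vertex}, $(Y_\Gamma)_\Q$ is CK for every stable graph $\Gamma$ of type $(g,n)$. By Lemma \ref{graphs}(ii) and (iii), each stratum of $(\Yb_\Gamma)_\Q$ has a CK envelope, so $(\Yb_\Gamma)_\Q$ is CK. By Proposition \ref{pure}, $M(\Yb_\Gamma)$ is a finite sum of motives $\La(a)[2a]$, necessarily with $a\ge0$. Thus $\Yb_\Gamma$ satisfies (BS) with $\La$ coefficients, because $\Spec(\Z)$ does.

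We now show, by descending induction on the number of edges, that $M(Y_\Gamma)$ is compact and mixed Tate and that $Y_\Gamma$ satisfies (BS). Each boundary stratum $\Sigma$ of $\Yb_\Gamma$ has these properties, since $M(\Sigma)$ is a summand of some $M(Y_{\Gamma'})$ by Lemma \ref{summand}. Remove the strata one at a time, starting with the deepest, as in \cite[Theorem 3.9]{Sou}. At each step $\Sigma$ is smooth and closed, of codimension $c\ge1$, in the remaining open set $Y$. The Gysin triangle
\[
M(Y\setminus\Sigma)\to M(Y)\to M(\Sigma)(c)[2c]
\]
preserves the class of compact mixed Tate motives. It also gives the exact sequence
\[
H^k(Y,\La(j))\to H^k(Y\setminus\Sigma,\La(j))\to H^{k+1-2c}(\Sigma,\La(j-c)),
\]
whose last term vanishes for $k\le0$. This completes the induction.

The graph without edges gives the assertions on $\m_{g,n}$ and $\mb_{g,n}$. Taking $\La=\Q$ and applying Lemma \ref{spec}(iii) gives (ii).
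\end{proof}

\section{The primes $p\le2g+1$}\label{small}
In this section $p$ is a prime and $\La=\Z_{(p)}$. We put
\[
(q,w)=(p,p-1)\ \text{ if $p$ is odd},\qquad (q,w)=(4,2)\ \text{ if $p=2$}.
\]

\begin{thm}\label{obstruction}
Let $g\ge1$ and $p\le2g+1$. For every $n$, neither $M(\m_{g,n})$ nor $M(\mb_{g,n})$ is mixed Tate in $\DM(\Spec\Z,\Z_{(p)})$.
\end{thm}

\subsection{A Chern class}
Let $\mathbb E$ be the Hodge bundle on $X=\mb_{g,n}$, and put
\[
\alpha=c_w(\mathbb E\oplus\mathbb E^\vee)\in H^{2w}(X,\La(w)).
\]
The next lemma adapts arguments of \cite{vdG,EvdG}.

\begin{lem}\label{chern}
The restriction of $\alpha$ to $X_{\F_p}$ is zero. If $g\ge1$ and $p\le2g+1$, the class of $\alpha$ in $H^{2w}(X(\C),\Z/q)$ has order $q$.
\end{lem}
\begin{proof}
Let $\Phi:C\to C'$ be the relative Frobenius of the universal curve in characteristic $p$. The logarithmic Cartier isomorphism \cite[Theorem 4.12]{Kat} gives an exact sequence
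\[
0\to\mc O_{C'}\to\Phi_*\mc O_C\to\Phi_*\omega_C\to\omega_{C'}\to0 .
\]
Taking direct images shows that the class of $\mathbb E\oplus\mathbb E^\vee$ in $K_0$ is fixed by Frobenius pull-back. Hence $\alpha=p^w\alpha$ on $X_{\F_p}$, and $1-p^w$ is a unit of $\La$.

Over $\C$, let $C_0$ be the curve $y^2=x^p-1$ if $p$ is odd, and $y^2=x^3-x$ if $p=2$. It has genus $w/2\le g$. The group $\Z/q$ acts on it, fixing the point at infinity, and each faithful character occurs once in $H^1(C_0,\C)$. Glue to that point a stable curve of type $(g-w/2,n+1)$ with trivial action. If this type is unstable, take $C_0$ itself, marked at infinity when $n=1$. We obtain a map $B(\Z/q)\to X(\C)$. It pulls $\alpha$ back to $\prod_{a\in(\Z/q)^\times}(at)=-t^w$, where $t$ generates $H^2(B(\Z/q),\Z)$. This class generates $H^{2w}(B(\Z/q),\Z/q)\simeq\Z/q$.
\end{proof}

\subsection{A consequence of the Tate property}
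\begin{lem}\label{support}
Let $D\subset X$ be closed and $U=X\setminus D$. If $M(U)$ is mixed Tate, then $\alpha$ is the image of a class $\beta\in H^{2w}_D(X,\La(w))$ whose restriction to the fibre over $\F_p$ is zero in cohomology with supports.
\end{lem}
\begin{proof}
For a motive $M$ over $\Z$, let $R(M)$ be the fibre of
\[
\on{RHom}(M,\La(w))\to\on{RHom}(M_{\F_p},\La(w)).
\]
By Lemma \ref{chern}, $\alpha$ lifts to $H^{2w}R(M(X))$. Since $R$ is exact, it suffices to show that $H^{2w}R(M)=0$ for $M=M(U)$.

There is no nonzero map $\La(a)\to\La(b)[k]$ for $a>b$, and $\on{REnd}(\La)=\La$. So $M$ has a weight filtration by objects $M_{\ge a}$ of the localizing subcategories generated by the $\La(b)$, $b\ge a$. Its graded pieces are $C_a\otimes\La(a)$, with $C_a$ a complex of $\La$-modules. The compact motives $M(U_r)$ have no cohomology of negative weight. Hence the map $M\to M/M_{\ge0}$ is zero, and $M=M_{\ge0}$.

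As $\F_p$ has no cohomology with $\La$ coefficients in nonzero weight, we get
\[
\on{RHom}(C_a,\La)\simeq R\Gamma(U_{\F_p},\La(a)).
\]
This complex lies in degrees $\le2a$. Next, $R(M_{\ge w})=0$. For $0\le a<w$ the complex $R\Gamma(\Spec\Z,\La(w-a))$ is perfect and lies in degrees $\le2(w-a)-1$. Therefore
\[
R(C_a\otimes\La(a))\simeq\on{RHom}(C_a,\La)\otimes^L R\Gamma(\Spec\Z,\La(w-a))
\]
lies in degrees $\le2w-1$. The same then holds for $R(M)$.
\end{proof}

\subsection{Cycles on a normal crossing divisor}
Recall that $k=\overline\F_p$, $W=W(k)$ and $K=W[1/p]\subset\C$. Let $A=(W/q)[[u]]$, with the Frobenius $\varphi$ sending $u$ to $u^p$. It is flat. Put $\varepsilon=u-p$, a non-zero-divisor of $A$.

Breuil--Kisin cohomology, reduced modulo $q$, attaches functorially to a smooth projective $W$-scheme $T$ a perfect complex of $A$-modules with a semilinear endomorphism $\varphi$. We write $\mathfrak H^i(T)$ for its cohomology. We use four properties; see \cite[Theorem 1.2]{BMS}, \cite[Theorem 1.8 and Corollary 15.5]{BS}, and \cite[\S9.1]{BL} for the last one.
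\begin{enumerate}
\item[(B1)] There is a flat injective ring map $A\to A'$, namely to $W(\C_p^\flat)/q$, with natural isomorphisms $\mathfrak H^i(T)\otimes_AA'\simeq H^i(T(\C),\Z/q)\otimes A'$.
\item[(B2)] The derived reduction of the complex modulo $u$ is, up to a Frobenius twist, the crystalline cohomology of $T_k$ over $W/q$.
\item[(B3)] For $T$ of relative dimension at most $m$ there is a map $\mathfrak H^i(T)\to\varphi^*\mathfrak H^i(T)$, natural in $T$, whose composite with the linearization of $\varphi$ is $\varepsilon^m$.
\item[(B4)] $\mathfrak H^{2e}(\p^e)$ is free on one generator $\eta$, and $\varphi(\eta)\in\varepsilon^eA\eta$.
\end{enumerate}

\begin{prop}\label{rigid}
Let $Z$ be smooth and projective over $W$, of relative dimension $d\ge w+2$. Let $D=\bigcup D_i$ be a relative strict normal crossing divisor. Suppose that $\beta\in H^{2w}_D(Z,\La(w))$ restricts to zero on the special fibre. Then the class of $\beta$ in $H^{2w}(Z(\C),\Z/q)$ is killed by $q/p$.
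\end{prop}
\begin{proof}
Put $m=d-1$, $e=d-w$ and $D_{ij}=D_i\cap D_j$.

\emph{Step 1: smooth representatives.} The class $\beta_K$ is a sum of cycles of codimension $w-1$ on the $D_{i,K}$. Since $(w-2)!$ is invertible in $\La$, these are combinations of Chern classes of elements of $K_0(D_{i,K})$ \cite[\S15.3]{Ful}. Such elements extend to the regular scheme $D_i$. Their Chern classes are polynomials in Segre classes of vector bundles. Hence they are combinations of push-forwards of products of very ample divisor classes on fibre products of projective bundles over $D_i$.

By Bertini's theorem on the special fibre, we find connected smooth projective $W$-schemes $T_a$ of relative dimension $e$, morphisms $f_a:T_a\to D_{i(a)}$ and $n_a\in\La$ such that $b=\sum n_af_{a*}[T_a]$ agrees with $\beta$ over $K$. By Lemma \ref{spec}(ii), $b_k=\beta_k=0$ in $\CH_e(D_k)\otimes\La$. Now the sequence
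\[
\bigoplus_{i<j}\CH_e(D_{ij,k})\to\bigoplus_i\CH_e(D_{i,k})\to\CH_e(D_k)\to0
\]
is exact, the first map being the difference of the two push-forwards. So the family $\big(\sum_{i(a)=i}n_af_{a*}[T_{a,k}]\big)_i$ is the image of a family $(\gamma_{ij})$ with coefficients in $\La$.

\emph{Step 2: traces.} Let $T$ be one of the $T_a$. By (B2) and Nakayama's lemma, $\mathfrak H^{2e}(T)$ is cyclic, and its reduction modulo $u$ is the top crystalline cohomology. By (B1) it is free of rank one. Consequently a morphism of degree prime to $p$ between two such schemes induces an isomorphism on $\mathfrak H^{2e}$.

Let $\sigma:T'\to T$ be the blow-up of a $W$-point, with exceptional divisor $E$. For $H$ sufficiently ample on $T$, the divisor $p\sigma^*H-E$ is ample, and its top self-intersection is $-1$ modulo $p$. A large multiple of it, prime to $p$, gives a finite morphism $\pi:T'\to\p^e_W$ of degree prime to $p$. Put
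\[
\on{Tr}_T=\deg(\pi)\,(\pi^*)^{-1}\sigma^*:\mathfrak H^{2e}(T)\to A\eta .
\]
This map commutes with $\varphi$. By functoriality it induces the usual traces under (B1) and (B2).

\emph{Step 3: a linear form.} Let
\[
\mathfrak N=\ker\Big(\bigoplus_i\mathfrak H^{2e}(D_i)\to\bigoplus_{i<j}\mathfrak H^{2e}(D_{ij})\Big),\qquad
\tau(\xi)=\sum_an_a\on{Tr}_{T_a}(f_a^*\xi_{i(a)})\quad(\xi\in\mathfrak N).
\]
Write $\tau(\mathfrak N)=J\eta$, with $J$ an ideal of $A$.

For $\xi\in\mathfrak N$, the crystalline classes $\bar\xi_i$ agree on the $D_{ij,k}$. Crystalline cycle classes over $W/q$ respect rational equivalence and push-forward \cite{Gro}. So by Step 1, the reduction of $\tau(\xi)$ modulo $u$ is $\sum_{i<j}\langle\gamma_{ij},\bar\xi_i-\bar\xi_j\rangle=0$. Thus
\begin{equation}\label{first}
J\subset uA .
\end{equation}
Since $\varphi$ is flat, the natural maps of (B3) restrict to $\mathfrak N\to\varphi^*\mathfrak N$. Hence $\varepsilon^m\mathfrak N\subset A\varphi(\mathfrak N)$. Apply $\tau$, use (B4) and cancel $\varepsilon^e$. As $m-e=w-1$, this gives
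\begin{equation}\label{second}
\varepsilon^{w-1}J\subset A\varphi(J).
\end{equation}

\emph{Step 4: conclusion.} Let $p$ be odd, so that $A=k[[u]]$. If $J=(u^c)$, then $c\ge1$ by \eqref{first}, and $p-2+c\ge pc$ by \eqref{second}. This is impossible, so $J=0$.

Let $p=2$. By \eqref{first} and \eqref{second}, $(u-2)J\subset u^2A$. So the coefficient of $u$ in any element of $J$ is killed by $2$ in $W/4$, and is therefore even. If the image of $J$ in $k[[u]]$ is $(u^c)$, then $c\ge2$, while $1+c\ge2c$ by \eqref{second}. Hence this image is zero, and $2J=0$.

In both cases $(q/p)\tau=0$. By (B1), the same holds for the corresponding form in Betti cohomology. For $\xi\in H^{2e}(Z(\C),\Z/q)$, the value of that form on the restrictions of $\xi$ to the $D_i$ is $\int_{Z(\C)}\beta\cup\xi$. Poincar\'e duality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $D$ be the boundary of $X$ or the empty set, and suppose that $M(X\setminus D)$ is mixed Tate. Take $\beta$ as in Lemma \ref{support}, and pull it back along the morphism $Z\to X$ of Lemma \ref{approx}(ii). By Proposition \ref{rigid}, $(q/p)\alpha$ vanishes in $H^{2w}(Z(\C),\Z/q)$, hence in $H^{2w}(X(\C),\Z/q)$. This contradicts Lemma \ref{chern}.
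\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $g\ge1$ and let $\La\subset\Q$ be arbitrary. If some prime $p\le2g+1$ is not invertible in $\La$, then $\La\subset\Z_{(p)}$. By extension of coefficients and Theorem \ref{obstruction}, neither $M(\m_{g,n})$ nor $M(\mb_{g,n})$ is mixed Tate.

Suppose now that $M(U)$ is mixed Tate, where $U=\m_{g,n}$. By compactness, for each $r$ some transition map $M(U_r)\to M(U_{r'})$ factors through a compact mixed Tate motive. By the Hodge realization \cite{Hub}, the rational cohomology of $U(\C)$ is then of Tate type. By \cite[Theorem 1.5]{CLPW} this forces $3g+2n\le24$.
\end{proof}

\begin{coro}
Let $g\ge1$ and $3g+2n\le24$. The integral cohomology of the stack $\mb_{g,n}(\C)$ has $p$-torsion if and only if $p\le2g+1$. With coefficients in $\Z[1/(2g+1)!]$, it is isomorphic to the Chow ring of $\mb_{g,n}$ over any field.
\end{coro}
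\begin{proof}
The class $c_w(\mathbb E\oplus\mathbb E^\vee)$ is torsion by Mumford's relation. For $p\le2g+1$ it is not divisible by $p$, by Lemma \ref{chern}. The rest follows from Theorem \ref{main}(iii), by base change and Betti realization.
\end{proof}

\section{Some open questions}
Theorem \ref{main} decides the mixed Tate property of $\m_{g,n}$ in all cases. It does not decide the Beilinson--Soul\'e vanishing when $g\ge1$ and $3g+2n\ge25$. Already for $\m_{1,11}$ this involves the motive of the cusp form of weight $12$, about which our method says nothing.

For $\mb_{g,n}$, Theorem \ref{obstruction} holds for all $g\ge1$ and all $n$, but the range of Theorem \ref{main}(iii) is probably not optimal. We do not know all the pairs for which $M(\mb_{g,n})$ is pure Tate with $\Q$ coefficients.

Finally, the obstruction at $p$ compares the fibres in characteristics $0$ and $p$. It does not determine when the motive with $\Z$ coefficients becomes mixed Tate over $\Spec(\Z[1/(2g+1)!])$.

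\end{document}
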